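\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Fuk}{\mathsf{Fuk}}
\newcommand{\FS}{\mathsf{FS}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\ep}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
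\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Stability conditions on Fukaya categories of\\ affine Calabi--Yau varieties}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
In this paper, we construct Bridgeland stability conditions on Fukaya categories from holomorphic volume forms, in arbitrary dimension. Let $V$ be any smooth affine variety with a nowhere vanishing algebraic volume form $\Omega$. For a general function $\Phi$ of large degree, we lift the exponential periods $\int e^{-u\Phi}\Omega$, for all $u\neq0$, to stability conditions on the Fukaya--Seidel category. If $\Omega$ has finite volume, as it does on the complement of an ample divisor in a projective Calabi--Yau manifold, we let $u$ tend to $0$ and obtain a stability condition on the wrapped Fukaya category with central charge $\int\Omega$. The proofs rest on a maximum principle for holomorphic families of stability conditions, and use neither a mirror nor a geometric flow.
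\end{quote}}

\section{Introduction}
In this paper, we turn holomorphic volume forms on affine varieties into stability conditions on their Fukaya categories.

Our starting point is the work of Gammage, McBreen and Webster on multiplicative hypertoric varieties. Having computed the wrapped Fukaya category of such a variety, they conjecture that its complex structure parameter determines a stability condition on that category \cite[Conjecture 1.6]{GMW}. Their evidence comes from an explicit skeleton and an explicit mirror. We study the same question for general affine varieties, where neither is available.

\subsection{Periods and stability}
The conjecture of \cite{GMW} is an instance of a prediction which goes back to the origins of stability conditions \cite{Dou,Br1,KS,Joy}.

\begin{conjecture}\label{conj:main}
A holomorphic volume form $\Omega$ on a K\"ahler manifold, well behaved at infinity if the manifold is not compact, gives a stability condition on a suitable Fukaya category, with central charge $Z(L)=\int_L\Omega$.
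\end{conjecture}

The program proposed in \cite{Joy} obtains Harder--Narasimhan filtrations from Lagrangian mean curvature flow, whose singularities are poorly understood. We will instead multiply $\Omega$ by $e^{-f}$, construct a stability condition by hand when the function $f$ is very large, and continue it analytically towards $f=0$.

\subsection{Fukaya--Seidel categories}
Throughout, $V\subset\C^m$ is a smooth connected affine variety of dimension $n\geq2$, with its Stein structure, and $\Omega$ is a nowhere vanishing algebraic $n$-form on $V$. We write $\Fuk(V)$ for the wrapped Fukaya category and $\FS(V,\Phi)$ for the Fukaya--Seidel category of a function $\Phi$, both graded by $\Omega$.

\begin{itheorem}\label{ith:A}
Let $\Phi$ be a general polynomial of sufficiently large degree. There is a unique holomorphic family of stability conditions $\sigma(u)$ on $\FS(V,\Phi)$, indexed by the universal cover of $\C^\times$, with the following properties.
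\begin{enumerate}
\item The central charge of $\sigma(u)$ is $\gamma\mapsto\int_\gamma e^{-u\Phi}\Omega$, and the support property holds on the whole lattice $H_n(V,\Re u\Phi\gg0)$.
\item For $u$ large on a general ray, the stable objects are the graded steepest descent thimbles of $u\Phi$.
\end{enumerate}
The family intertwines the deck transformation with the monodromy autoequivalence.
\end{itheorem}

No assumption is made on the behavior of $\Omega$ at infinity. For example, the theorem applies to every smooth affine algebraic symplectic variety, including the smooth affine multiplicative hypertoric varieties and K-theoretic Coulomb branches discussed in \cite{GMW}.

\subsection{Wrapped Fukaya categories}
We say that $\Omega$ has {\bf finite volume} if $\int_V|\Omega\wedge\overline\Omega|<\infty$, or equivalently if $\Omega$ extends holomorphically to a smooth compactification of $V$. Such a form can be integrated over classes in
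\[
\Gamma:=H_n^{BM}(V;\Z)/\text{torsion}.
\]
Our main result is the following.

\begin{itheorem}\label{ith:B}
Suppose that $\Omega$ has finite volume.
\begin{enumerate}
\item There are a homomorphism $\cl\colon K_0(\Fuk(V))\to\Gamma$, sending every closed brane to its fundamental class, and a stability condition on $\Fuk(V)$ with central charge $Z(E)=\int_{\cl(E)}\Omega$, which has the support property on $\Gamma$.
\item If $V=Y\setminus D$, with $Y$ smooth projective and $D$ a smooth ample divisor, we can take $\cl$ to send every brane, closed or not, to its fundamental class. Thus $Z(L)=\int_L\Omega$ for all branes $L$.
\end{enumerate}
\end{itheorem}

In (2), we may take for $Y$ any projective manifold with trivial canonical bundle, at any point of its complex moduli space. So Conjecture \ref{conj:main} holds at the large volume limit of every projective Calabi--Yau manifold. We may also take for $D$ a smooth canonical divisor in a canonically polarized manifold.

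\subsection{Compact Calabi--Yau manifolds}
Following Seidel \cite{Se1}, one passes from $V$ to a Calabi--Yau compactification $Y$ by deforming the Fukaya category over $\Bbbk[[q]]$ and inverting $q$. Haiden, Katzarkov, Kontsevich and Pandit have shown that a stability condition on the special fiber of such a deformation induces one on the generic fiber \cite{HKKP}. Theorem \ref{ith:B} supplies the input for their result. (The generic fiber is defined in Appendix \ref{app:def}.)

\begin{itheorem}\label{ith:C}
Suppose that $\Omega$ has finite volume. The generic fiber of every curved $A_\infty$-deformation of the wrapped Fukaya category of $V$ over $\Bbbk[[q]]$, with $\deg q=0$, has a stability condition with central charge $\int\Omega$ and the support property on $\Gamma$.
\end{itheorem}

\begin{warning}
The deformation which counts disks in $Y$ is constructed for closed branes in \cite{PS}. Its extension to the wrapped category is constructed in \cite{BES,Rab} for monotone $Y$, and is conjectured in \cite{BES} for Calabi--Yau $Y$. Theorem \ref{ith:C} reduces Conjecture \ref{conj:main} for projective Calabi--Yau manifolds, in this model of the Fukaya category, to the construction of that extension. We do not carry out that construction here.
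\end{warning}

\begin{remark}
We prove nothing about special Lagrangian representatives, and we do not show that the stability condition of Theorem \ref{ith:B} is independent of the auxiliary function $\Phi$. Multiplicative hypertoric varieties have infinite volume, so only Theorem \ref{ith:A} applies to them, and \cite[Conjecture 1.6]{GMW} itself does not follow from our results.
\end{remark}

\subsection{Relation with earlier work}
For $n=1$, Theorems \ref{ith:A} and \ref{ith:B} correspond to the stability conditions which Haiden, Katzarkov and Kontsevich attach to flat surfaces \cite{HKK}. The higher dimensional cases of Conjecture \ref{conj:main} that we know of rely on a reduction to curves or on mirror symmetry. Examples are the threefolds fibered over curves in \cite{BS,Smi}, the $A_2$ singularity in \cite{BQS}, and the products in \cite{Fan}, where the statement for Fukaya--Seidel categories is recorded as a folklore conjecture. Kapota and Solomon \cite{KaS} give a general construction which is conditional on the termination of a geometric process. On the B-side, Li has constructed stability conditions on all projective manifolds \cite{Li}; we do not use this.

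Several of our tools are borrowed. The t-structure of an exceptional collection is from \cite{BBD,Bez}, and our local model at a caustic is the $A_2$ family of \cite{BQS}, for which we give a direct construction. Passing to the quotient by objects whose mass tends to zero is an idea found in \cite{HJR}, where convergence of the path is a hypothesis; here we have to prove it. The arguments of Section \ref{sec:max} adapt the classical continuity principle of Hartogs and the cutoff method for gradient estimates.

\subsection{Notation and conventions}
We work over a field $\Bbbk$, and Fukaya categories are derived and split-closed. A {\bf brane} is an exact, graded, spin Lagrangian which is cylindrical at infinity. Its grading is a function $\vartheta$ such that $e^{-i\pi\vartheta}\Omega$ is real on it, and this real form orients it. As in \cite{Joy}, the shift $[1]$ increases $\vartheta$ by $1$. Our categories are therefore opposite to those of \cite{Se2,GPS}; in their conventions, central charges should be conjugated.

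We abbreviate ``Harder--Narasimhan'' to HN, and write $\nabla^2$ for the Laplacian. The letter $C$ denotes a positive constant which may change from line to line.

\section{A maximum principle for stability conditions}\label{sec:max}
In this section, $\cC$ is any triangulated category with a homomorphism from $K_0(\cC)$ to a normed lattice $\Lambda$ of finite rank.

\subsection{Recollections}
All stability conditions $\sigma=(Z,\cP)$ have the {\bf support property}: $\|E\|\leq C|Z(E)|$ for semistable $E$. We call $C$ a support constant. We use the following standard facts, for which see \cite[\S\S6--8]{Br1}, \cite[\S9]{Br2} and \cite[\S3 and Appendix B]{BM}.
\begin{itemize}
\item[(B1)] The map $\Stab(\cC)\to\Hom(\Lambda,\C)$ is a local homeomorphism from a Hausdorff space. A ball around $Z$, of radius depending only on the support constant, lifts to stability conditions whose slicings are within distance $1/8$ of $\cP$. Support constants are locally bounded.
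\item[(B2)] Stability of an object is an open condition, and existence of a semistable object of a given class is a closed one. Along a real analytic path, the HN filtration of a fixed object is locally constant away from a discrete set.
\end{itemize}
By (B1), two lifts of a connected family of central charges which agree at one point agree everywhere. For $\tau\in\R$, we set
\[
m^\tau(E)=\sum_A|Z(A)|\,e^{\tau\phi(A)},\qquad m(E)=m^0(E),
\]
where $A$ runs over the HN factors of $E$. This is continuous in $\sigma$. If $H^0_\theta$ is cohomology for the heart $\cP(\theta,\theta+1]$, then
\begin{equation}\label{eq:crofton}
m^\tau(E)=c_\tau\int_\R e^{\tau\theta}\,\Im\big(e^{-i\pi\theta}Z(H^0_\theta E)\big)\,d\theta
\end{equation}
for a constant $c_\tau>0$. So $m^\tau$ is subadditive in exact triangles, as shown in \cite{Ike}.

\begin{lemma}\label{lem:tilt}
Let $\sigma,\sigma'$ have the same central charge, and suppose that $\cP(>\theta+1)\subset\cP'(>\theta')\subset\cP(>\theta)$ for some $\theta\leq\theta'<\theta+1$. Then $\sigma=\sigma'$.
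\end{lemma}
\begin{proof}
The heart $\cP'(\theta',\theta'+1]$ is the tilt of $\cP(\theta,\theta+1]$ at a torsion pair. Nonzero torsion objects have central charge of phase in $(\theta',\theta+1]$. They are closed under quotients, so they lie in $\cP(\theta',\theta+1]$. Dually, the torsion-free objects lie in $\cP(\theta,\theta']$. Hence the tilt is $\cP(\theta',\theta'+1]$.
\end{proof}

\subsection{The maximum principle}
Let $K\subset\C$ be the closure of a bounded domain. Suppose that stability conditions $\sigma_s$ and homomorphisms $W_s\colon\Lambda\to\C^k$ depend holomorphically on $s$ near $K$, and put $M_E(s)=W_s(E)/Z_s(E)$.

\begin{lemma}\label{lem:max}
Let $F(s,M)$ be continuous, and convex in $M$, and put $F_E(s)=F(s,M_E(s))$. Let $\mu$ be the supremum of $F_E(s)$ over $s\in K$ and $\sigma_s$-semistable $E$, and suppose that the supremum over $s\in\partial K$ is smaller. Then for each $\mu'<\mu$, there are an interior point $s_0$ and a $\sigma_{s_0}$-stable object $E$ such that $F_E(s_0)>\mu'$, and such that $\nabla^2F_E(s_0)\leq0$ if $F_E$ is smooth near $s_0$.
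\end{lemma}
\begin{proof}
By the support property, $M_E(s)$ is bounded on semistable objects, $|Z_s(E)|$ is bounded below, and only finitely many classes have $|Z_s(E)|$ below a given bound. With (B2), this shows that
\[
F_E(s)-\eta\log|Z_s(E)|
\]
attains its maximum over semistable pairs for each $\eta>0$, say at $(s_0,E)$. For small $\eta$, the value $F_E(s_0)$ is as close to $\mu$ as we like, so $s_0$ is interior.

The vector $M_E(s_0)$ is a convex combination of the vectors $M_A(s_0)$ for the stable factors $A$ of $E$. If $E$ were not stable, some factor would have $F_A(s_0)\geq F_E(s_0)$ and smaller mass, contradicting maximality. So $E$ is stable, and remains so near $s_0$. Thus $F_E$ plus a harmonic function has a local maximum at $s_0$.
\end{proof}

\begin{corollary}\label{cor:max}
If $\|W_s(E)\|\leq C|Z_s(E)|$ holds for all $\sigma_s$-semistable $E$ when $s\in\partial K$, then it holds with the same $C$ for all $s\in K$.
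\end{corollary}
\begin{proof}
Take $F=\|M\|^2+\eta|s|^2$, for which $\nabla^2F_E>0$, and let $\eta\to0$.
\end{proof}

\begin{proposition}\label{prop:hartogs}
Let $Z\colon B\to\Hom(\Lambda,\C)$ be a holomorphic map from a complex manifold, and let $K_a\subset B$, for $a\in[0,1]$, be a continuous family of closed holomorphic disks. Any continuous lift of $Z$ to $\Stab(\cC)$ over $K_0$ and all the circles $\partial K_a$ extends over all the disks $K_a$.
\end{proposition}
\begin{proof}
By compactness, one support constant works on all the circles. By Corollary \ref{cor:max}, it works on each disk over which the lift has been extended. By (B1), we can then extend the lift over an interval in $a$ of fixed length. The extension agrees with the given lift on the circles, by uniqueness of lifts.
\end{proof}

\subsection{A gradient estimate}
We will also need to control a family near a regular singular point. Let $\sigma_s$ be a holomorphic family on a right half-plane, and write $x=\Re s$. Suppose that every function $y=Z_s(\gamma)$ satisfies
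\begin{equation}\label{eq:ode}
y^{(k+1)}=b_1(e^{-s})\,y'+\dots+b_k(e^{-s})\,y^{(k)},
\end{equation}
where the $b_j$ are holomorphic near $0$, and that the roots of $\alpha^k=\sum_jb_j(0)\alpha^{j-1}$ are real and negative. Put $M_j=y^{(j)}/y$ and $M=(M_1,\dots,M_k)$.

\begin{proposition}\label{prop:grad}
The following hold uniformly over $\sigma_s$-semistable objects.
\begin{enumerate}
\item For $x$ large, $\|M\|\leq C$.
\item If $\Re\zeta>0$, there are $\kappa,\beta,C>0$ such that $\Re(\zeta M_1)\leq-\kappa\|M\|+Ce^{-\beta x}$ for $x$ large.
\item As $x\to\infty$, we have $\Im M_1\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Note that $M_j'=M_{j+1}-M_1M_j$.

(1) On the unit disk around a point $s_1$, put $\chi=\eta(1-|s-s_1|^2)$, $v_j=\chi^jM_j$ and $F=\sum_{j\leq k}|v_j|^2$, with $\eta\leq1$. Where $F\leq1$, equation \eqref{eq:ode} gives $v_{k+1}=O(\eta)$, and
\[
\chi^2\,\nabla^2F_E\geq2\sum_{j=1}^k|v_{j+1}-v_1v_j|^2-C\eta^2.
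\]
If $v_{k+1}=0$, the sum vanishes only when all $v_j=0$. Hence there is an $\eta_0$, independent of $s_1$, such that $\nabla^2F_E>0$ wherever $1/2\leq F\leq1$ and $\eta\leq\eta_0$. Since $F=0$ on the boundary, Lemma \ref{lem:max} shows that $\sup F\neq1$ for $\eta\leq\eta_0$. This supremum is continuous in $\eta$ and vanishes at $\eta=0$. So it is less than $1$ at $\eta_0$, which bounds $M(s_1)$.

(2) Put $\Theta=\kappa\|M\|+\Re(\zeta M_1)$. We have $M'=(\mathsf B-M_1)M$, where $\mathsf B$ is the companion matrix of the $b_j$. By (1), if $\kappa$ is small, the inequality $\Theta>0$ keeps $M_1$ a definite distance from the roots $\alpha$. So for $x\geq x_0$ it implies $\|M'\|\geq C^{-1}\|M\|$, and hence
\[
\nabla^2\Theta=\kappa\nabla^2\|M\|\geq\kappa\|M'\|^2/\|M\|\geq\beta^2\Theta
\]
for some $\beta>0$. Choose $C_0$ with $\Theta<C_0e^{-\beta x_0}$ on the line $x=x_0$, and put
\[
F=\Theta-C_0e^{-\beta x}-\eta\big(e^{\beta x}+\cosh(\beta\Im s)\big).
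\]
This is convex in $M$, is at most $0$ on the boundary of a large rectangle with left side on $x=x_0$, and has $\nabla^2F_E>0$ wherever $F_E>0$. By Lemma \ref{lem:max}, $F\leq0$. Now let $\eta\to0$.

(3) Apply (1) and (2) with $\zeta=\eta\pm i$ and $\eta>0$ small.
\end{proof}

\section{Stability conditions on Fukaya--Seidel categories}\label{sec:FS}
We now prove Theorem \ref{ith:A}. We place the functions $u\Phi$ at the centers of holomorphic disks whose boundaries consist of functions with widely separated critical values, and apply Proposition \ref{prop:hartogs}.

\subsection{The superpotentials}
\begin{lemma}\label{lem:tame}
A general polynomial $\Phi$ of degree $d$ satisfies $|\nabla(\Phi|_V)|\geq C^{-1}|x|^{d-1}$ at all large $x\in V$.
\end{lemma}
\begin{proof}
Let $L\subset T^*\C^m$ be the limit of the conormal varieties of $\eta V$ as $\eta\to0$. It has dimension at most $m$, and is invariant under scaling the base and the fiber separately. Let $\Phi_d$ be the leading form of $\Phi$. For $y\neq0$, the covector $d\Phi_d(y)$ can be prescribed freely, so for general $\Phi_d$ the set of $y\neq0$ with $(y,d\Phi_d(y))\in L$ is finite. It is invariant under scaling, so it is empty. If the inequality failed along a sequence $x_k\to\infty$, a limit of $x_k/|x_k|$ would lie in this set.
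\end{proof}

Fix a large integer $e$, as specified in Appendix \ref{app:est}, and a general pair of polynomials $(\Phi,g)$ of degrees $d=e+1$ and $e$. We consider the functions
\[
f=u\Phi+wg,\qquad(u,w)\in B:=\widetilde{\C^\times}\times\C.
\]
Polynomials of degree $e$ have arbitrary $3$-jets at any four points, so a dimension count gives the following. The function $g$ is Morse with distinct critical values. So is $\Phi+zg$, except at finitely many nonzero {\bf special} values of $z$. At a special value there is just one degeneration: either two Morse points share a critical value, or there is an $A_2$ point which the pencil unfolds transversally.

Lemma \ref{lem:tame} holds for each $f$, locally uniformly on $B$. By curve selection, the projection of the Euler field to $TV$ is $x+o(|x|)$. The lemma lets us correct it by $o(|x|)$ to a vector field $X$ with $Xf=d\cdot f$ or, where $f$ is bounded, with $Xf=0$. It follows that the fibers over a disk are transverse to all large spheres, and that a large region $\{|f|\leq\rho_1,\ |x|\leq\rho_2\}$ has completion $V$. When $f$ is Morse, this region is a Stein Lefschetz fibration in the sense of \cite{GP}.

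\subsection{Floer-theoretic input}
Let $F$ be the fiber of $f$ near $-\infty$, viewed as a stop. The pairs $(V,F)$ deform with $f$, so their partially wrapped categories form a local system on $B$. We identify them all with $\cC=\FS(V,\Phi)$. In the same way, we identify all the groups $H_n(V,\Re f\gg0)$ with one lattice $\Lambda$. The periods
\[
Z_f(\gamma)=\int_\gamma e^{-f}\Omega
\]
give a holomorphic map $B\to\Hom(\Lambda,\C)$. We write $\gamma\mapsto\bar\gamma$ for the natural map $\Lambda\to\Gamma$, which is invariant under monodromy. We use only the following facts from Floer theory.
\begin{itemize}
\item[(F1)] (\cite[Part III]{Se2}, \cite{GPS}.) The graded thimbles over a distinguished set of vanishing paths, ordered clockwise from the stop, form a full exceptional collection. Morphisms from earlier to later thimbles are given by Floer cohomology of vanishing cycles. Moving one path across another critical value, keeping the grading at the critical point, is a mutation. A continuously varying thimble gives a constant object.
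\item[(F2)] We have $K_0(\cC)=\Lambda$, and the class of a brane is its fundamental class. Indeed, a thimble whose end has been moved next to the stop needs no further wrapping, so its Euler pairing with a brane is an intersection number.
\item[(F3)] (\cite[Theorem 1.3]{Syl}.) The cup functor $\cup\colon\Fuk(F)\to\cC$ has a right adjoint $\cap$, and there is an exact triangle of functors
\[
\cup\cap\longrightarrow\mathrm{id}\xrightarrow{\ \st\ }\Psi,
\]
where $\Psi$ is the autoequivalence obtained by carrying the stop once around the circle at infinity. Thus $\Psi$ is the monodromy of $\cC$ for a generator of the deck group of $B$.
\item[(F4)] (Stop removal, \cite{GPS}.) If $\cD\subset\cC$ is the thick subcategory generated by the image of $\cup$, then $\Fuk(V)$ is the split closure of $\cC/\cD$.
\end{itemize}

\subsection{The semiclassical region}
Suppose that $f$ is Morse with distinct critical values $\lambda_1,\dots,\lambda_r$. Call $\ep\in[0,\pi)$ generic if no $\lambda_j-\lambda_k$ is parallel to $e^{-i\ep}$. For such $\ep$, let $\Delta_j^\ep$ be the thimble over the ray $\lambda_j+e^{-i\ep}\R_{\geq0}$. We grade its germ at the critical point continuously in $\ep$, so that for $\ep=0$ the grading at that point is a number $\vartheta_j\in[0,1)$. Put
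\[
\phi_j=\vartheta_j-\Im\lambda_j/\pi.
\]
The pairs $(f,\ep)$ range over a semialgebraic set. It has a finite partition into connected pieces on which the graded thimbles vary continuously. So, up to autoequivalence, only finitely many exceptional collections arise. In particular, the dimensions and degrees of the spaces $\Hom^\bullet(\Delta_j^\ep,\Delta_k^\ep)$ are uniformly bounded, and so are the classes of the thimbles in $\Gamma$.

\begin{definition}\label{def:sc}
We call $f$ {\bf $N$-semiclassical} if there are numbers $a_j>0$ such that, for all $j\neq k$ and all generic $\ep\in[0,\pi/3]$,
\[
|\lambda_j-\lambda_k|\geq N\big(1+|\log(a_j/a_k)|\big),\qquad
\left|\frac{Z_f(\Delta_j^\ep)}{a_je^{i\pi\vartheta_j-\lambda_j}}-1\right|\leq\frac1N.
\]
\end{definition}

Call $\theta\in\R$ admissible if its distance from $\bigcup_j(\phi_j+\Z)$ exceeds $1/(4r)$. For generic $\ep\in[\pi/4,3\pi/4]$, let $\cU_\theta$ be the extension closure of the objects $\Delta_j^\ep[l]$ with $\phi_j+l>\theta$.

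\begin{proposition}\label{prop:sc}
Let $N$ be large and let $f$ be $N$-semiclassical. Then $\cU_\theta$ is independent of $\ep$, and there is a unique stability condition $\sigma_f$ with central charge $Z_f$ and with $\cP(>\theta)=\cU_\theta$ for all admissible $\theta$. It is continuous in $f$. The heart $\cP(\theta,\theta+1]$ has finite length, and for generic $\ep\in[\pi/4,\pi/3]$, its simple objects $S_1,\dots,S_r$ satisfy
\begin{equation}\label{eq:simple}
\pm[S_j]=[\Delta_j^\ep]+\sum_{|\arg(\lambda_k-\lambda_j)|\leq\pi/3}n_{jk}[\Delta_k^\ep],\qquad|n_{jk}|\leq C.
\end{equation}
\end{proposition}
\begin{proof}
We recall the t-structure of a full exceptional collection $E_1,\dots,E_r$ with finite dimensional graded morphism spaces \cite[\S1.4]{BBD}, \cite{Bez}. The objects $E_j[l]$ with $l\geq0$ generate, under extensions, the aisle of a bounded t-structure. Its heart has finite length, and its simple objects are the unique simple quotients $S_j$ of the $H^0(E_j)$. The object $S_j$ is the intermediate extension of $E_j$. It is obtained from $E_j$ by taking successive cones on truncations of the evaluation maps from $E_{j-1},\dots,E_1$.

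Apply this to the shifts $\Delta_j^\ep[l_j]$ with $\phi_j+l_j\in(\theta,\theta+1)$. The aisle is $\cU_\theta$. The class $(-1)^{l_j}[S_j]-[\Delta_j^\ep]$ is a combination, with bounded coefficients, of earlier thimbles. These are the $\Delta_k^\ep$ for which $\lambda_k-\lambda_j$ lies in the half-plane
\[
H_\ep=\{-\ep<\arg<\pi-\ep\}.
\]

When $\ep$ crosses a nongeneric value, (F1) changes $\Delta_j^\ep$ by extensions with bounded shifts of those $\Delta_k^\ep$ for which $\lambda_k$ lies on the ray from $\lambda_j$. For these, $\phi_k-\phi_j\geq N/5-1$. So for large $N$, neither $\cU_\theta$ nor $H^0(\Delta_j^\ep[l_j])$ changes, and $S_j$ is independent of $\ep$.

Now start with a generic $\ep'\in[2\pi/3,3\pi/4]$ and decrease it to $\ep$. The rays we cross point into $H_{\ep'}$, so the expansion of $[S_j]$ continues to involve only $j$ and those $k$ with $\lambda_k-\lambda_j\in H_{\ep'}$. At the end, these differences also lie in $H_\ep$. This proves \eqref{eq:simple}.

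By Definition \ref{def:sc}, the first term of \eqref{eq:simple} dominates in $Z_f(S_j)$. So for large $N$, the phase of $Z_f(S_j)$ lies in $(\theta,\theta+1)$, at distance at least $1/(8r)$ from the endpoints. Thus the heart and $Z_f$ define a stability condition. It is independent of $\theta$ by Lemma \ref{lem:tilt}. It is continuous in $f$, since the same heart serves for all nearby $f$.
\end{proof}

We fix such an $N$. The following estimate is proved in Appendix \ref{app:est}.

\begin{proposition}\label{prop:far}
There are $\rho,T>0$ such that $u\Phi+wg$ is $N$-semiclassical whenever $|w|\geq\max(\rho,T|u|)$. On the part of this region where $|w|=\rho$, we have $a_j\geq C^{-1}(1+|\lambda_j|)^{-C}$.
\end{proposition}

\subsection{The first disk}
To start the continuation, we need one disk which lifts entirely. It will be semiclassical away from the special values, near which we use the following charts.

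\begin{lemma}\label{lem:split}
Let $E_1,\dots,E_r$ be a full exceptional collection, and let $Z(E_j)\in\R_{>0}e^{i\pi\psi_j}$. Suppose that $\Hom(E_j,E_k[l])\neq0$ with $j<k$ implies $\psi_k+l>\psi_j+2$. We allow one exception: a pair with $\Hom^\bullet(E_j,E_{j+1})=\Bbbk$ in degree $0$ and $\psi_{j+1}>\psi_j$. Then there is a unique stability condition with central charge $Z$ in which each $E_j$ is stable of phase $\psi_j$, and it is continuous in these data. If there is no exception, every stable object is a shift of some $E_j$.
\end{lemma}
\begin{proof}
Choose a generic $\theta$, between $\psi_j$ and $\psi_{j+1}$ if there is an exception. The shifts of the $E_k$ with phases in $(\theta,\theta+1)$ have no morphisms of degree $\leq0$ between them, so they are the simple objects of a heart \cite[Lemma 3.14]{Mac}. This heart must be $\cP(\theta,\theta+1]$, and it defines the stability condition. If there is no exception, it is semisimple.
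\end{proof}

Suppose that $f$ is semiclassical and that the numbers $\Im\lambda_j$ are far apart. Then the proof of Proposition \ref{prop:sc} lets us decrease $\ep$ to $0$ without changing $\cU_\theta$. So $\sigma_f$ is given by Lemma \ref{lem:split} for the horizontal thimbles $\Delta_j^0$, with $\psi_j$ close to $\phi_j$.

\begin{proposition}\label{prop:first}
For some $u$ with $T|u|\geq\rho$, the stability conditions $\sigma_f$ on the circle $|w|=T|u|$ extend to a lift of $Z_f$ over the disk it bounds, which is semiclassical at $w=0$.
\end{proposition}
\begin{proof}
Write $f=u(\Phi+zg)$ with $|z|\leq T$. Fix $\arg u$ so that, at each special value $z_0$, distinct critical values of $f$ have distinct imaginary parts. Choose small disks around the special values, and let $R=|u|$ be large. Outside the small disks, $f$ is $N$-semiclassical by stationary phase, and we use $\sigma_f$. On a small disk, the imaginary parts of the critical values are at least $R/C$ apart, except for the colliding pair. We will lift $Z_f$ over it by Lemma \ref{lem:split}. It is enough to match this lift with $\sigma_f$ at one point of the small circle.

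If two Morse points share a critical value at $z_0$, their vanishing cycles are disjoint and their thimbles are orthogonal. The lemma then applies to the horizontal thimbles over the whole small disk. It gives $\sigma_f$ at a boundary point where the two imaginary parts differ.

If there is an $A_2$ point, then in local coordinates
\[
f/R=\lambda(z)+y_1^3/3-\zeta y_1+y_2^2+\dots+y_n^2,
\]
where $\zeta$ is a coordinate at $z_0$. For $\zeta<0$, let $X_-$ and $X_+$ be the horizontal thimbles of the upper and lower critical values of the pair. Their vanishing cycles meet once. So after a shift, we have a triangle
\[
X_-\to X_+\to X_0\to X_-[1],
\]
in which any two consecutive terms form an exceptional pair with one morphism, of degree $0$. The three classes are the three Airy contours, and correspond to the functions
\[
A_\pm(\zeta)=\tfrac12(\Bi\pm i\Ai)(\zeta)=e^{\pm i\pi/6}\Ai(e^{\pm2\pi i/3}\zeta),\qquad A_0=i\Ai.
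\]
On the sector $S=\{|\arg(-\zeta)|\leq\pi/3\}$, the functions $A_\pm$ have no zeros, and $|A_\pm'/A_\pm|\leq C(1+|\zeta|^{1/2})$. So on $S$, the uniform expansion of \cite{CFU} reads
\[
Z_f(X_\pm)=c\,R^{1/6-n/2}e^{-R\lambda(z)}A_\pm(R^{2/3}\zeta)\big(1+O(R^{-1/3}+|\zeta|^{1/2})\big),\qquad c\neq0.
\]
Consider the branch of $\arg(A_+/A_-)$ on $S$ with value $\pi/3$ at the origin. On the boundary rays, it equals $\arctan\big((\Bi/\Ai)(|\zeta|)\big)\in[\pi/3,\pi/2)$. At infinity, it is $\frac\pi2+\frac43\Re(-\zeta)^{3/2}+o(1)$. Being harmonic, it is at least $\pi/3$ on $S$.

Thus Lemma \ref{lem:split} applies over $S$ to $X_-$, $X_+$ and the remaining horizontal thimbles. By symmetry, it applies over the two rotated sectors to the other two pairs. At $\zeta=0$, consecutive terms of the triangle have phases differing by about $1/3$, so all of them are stable in each of the three charts. The three lifts therefore agree at $\zeta=0$, and glue to a lift over the small disk.

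At a boundary point with $\zeta<0$, this lift and $\sigma_f$ have the same stable objects. The phases of $X_\pm$ can differ between the two only by even integers, which are independent of $R$. Adding a common even integer to the phases in our charts, we may assume that these differences are $(0,2l)$. Proposition \ref{prop:sc} remains valid, for $R$ large, if we add fixed even integers to the $\phi_j$. By uniqueness of lifts, our lift is given by this modified construction all along the small circle. After one turn, the two critical points are exchanged, and the differences become $(2l,0)$. Our lift is single valued, so $l=0$.
\end{proof}

\subsection{The global family}
\begin{proof}[Proof of Theorem \ref{ith:A}]
The disks $K_u=\{u\}\times\{|w|\leq\max(\rho,T|u|)\}$ have semiclassical boundaries, by Proposition \ref{prop:far}. One of them lifts, by Proposition \ref{prop:first}, so all of them lift, by Proposition \ref{prop:hartogs}. Each lift is determined by its boundary values, and by (B1) it is continuous in $u$. Let $\sigma(u)$ be its value at $w=0$.

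The function $u\Phi$ is semiclassical for all large $|u|$, and $\sigma(u)=\sigma_{u\Phi}$ at one such point, hence at all of them. Property (2) now follows from Lemma \ref{lem:split}, and uniqueness from uniqueness of lifts. Monodromy takes graded thimbles to graded thimbles with the same germs. So it respects the family $\sigma_f$, and hence the whole lift.
\end{proof}

The disks also give an estimate which is uniform as $u\to0$.

\begin{proposition}\label{prop:support}
There is a constant $C$ such that $\|\bar E\|\leq C|Z_{u\Phi}(E)|$ whenever $|u|\leq\rho/T$ and $E$ is $\sigma(u)$-semistable.
\end{proposition}
\begin{proof}
It is enough to bound $W(E)=\int_{\bar E}\eta$ for one compactly supported closed $n$-form $\eta$ at a time. By Corollary \ref{cor:max}, it is enough to do so for $\sigma_f$ with $|w|=\rho$. The central charges of the simple objects $S_j$ lie in a cone of angle at most $\pi(1-1/(4r))$, so it is enough to treat $E=S_j$.

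By \eqref{eq:simple}, $|W(S_j)|\leq C$. The functions $f$ are uniformly bounded on the support of $\eta$. So $W(S_j)=0$ unless the cone $\lambda_j+\{|\arg|\leq\pi/3\}$, which contains the rays of all the thimbles in \eqref{eq:simple}, meets a fixed disk. In that case $-\Re\lambda_j\geq|\lambda_j|/2-C$, and Proposition \ref{prop:far} gives $|Z_f(S_j)|\geq\frac12a_je^{-\Re\lambda_j}\geq C^{-1}$.
\end{proof}

\section{Removing the stop}\label{sec:limit}
From now on, $\Omega$ has finite volume. We put $u=e^{-s}$ and write $\sigma_s=(Z_s,\cP_s)$ for $\sigma(u)$. We will show that $\sigma_s$ converges as $s\to+\infty$ on a quotient of $\cC$, and then compare this quotient with $\Fuk(V)$.

\subsection{Convergence of masses}
Put $Z_\infty(\gamma)=\int_{\bar\gamma}\Omega$.

\begin{lemma}\label{lem:ode}
The family $\sigma_s$ satisfies the hypotheses of Proposition \ref{prop:grad}, and for $\Re s$ large,
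\begin{equation}\label{eq:close}
|Z_s-Z_\infty|\leq C\,\|M\|\,|Z_s|.
\end{equation}
\end{lemma}
\begin{proof}
On a small sector in $u$, a class $\gamma$ is represented by a semialgebraic cycle whose image under $\Phi$ is a ray outside a compact set. The form $\Omega$ extends to a compactification, so it is absolutely integrable on this cycle. By dominated convergence, $Z_s(\gamma)\to Z_\infty(\gamma)$ as $u\to0$ in the sector.

The monodromy of $\Lambda$ is quasi-unipotent, by the exact sequence $H_n(V)\to\Lambda\to H_{n-1}(F)$ and the monodromy theorem. Hence the derivatives $Z_s'(\gamma)$ are finite sums of terms $u^\alpha(\log u)^jh(u)$, with $h$ holomorphic and $\alpha$ a positive rational number. Together with $u$, they span a nonzero finite dimensional space which is invariant under monodromy. By Fuchs' theorem, it is the solution space of an equation with a regular singular point at $u=0$, and the exponents there are positive. This is \eqref{eq:ode}. Its solutions have exponentially decaying derivatives, and integrating $Z_s'$ from $s$ to $+\infty$ gives \eqref{eq:close}.
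\end{proof}

Let $\tau\in\{0,\pm1,\pm2\}$, and move $s$ along a ray of direction $\xi\in\{1,1\pm i\}$. The logarithmic derivative of $|Z_s(A)|e^{\tau\phi_s(A)}$ is $\Re(\zeta M_1)$, where $\zeta=(1-i\tau/\pi)\xi$ has positive real part. By (B2) and Proposition \ref{prop:grad}, away from a discrete set,
\begin{equation}\label{eq:decay}
\frac d{dx}m_s^\tau(E)\leq-\kappa\sum_A|Z_s(A)|\,e^{\tau\phi_s(A)}\|M_A\|+Ce^{-\beta x}m_s^\tau(E).
\end{equation}
So if $s'$ lies on one of these rays from $s$, then
\begin{equation}\label{eq:mono}
m_{s'}^\tau(E)\leq(1+Ce^{-\beta\Re s})\,m_s^\tau(E)
\end{equation}
for all $E$. In particular, $m_s^\tau(E)$ has a finite limit $m_\infty^\tau(E)$ along the real axis.

\begin{lemma}\label{lem:atoms}
For each object $E$, there is a real sequence $s_k\to\infty$ with the following properties. The $\sigma_{s_k}$-HN factors of $E$ with $Z_\infty\neq0$ are objects $A_{1,k},\dots,A_{l,k}$, whose classes $\gamma_j\in\Gamma$ do not depend on $k$ and whose phases have limits $\psi_j$. The other factors have total mass tending to $0$. Moreover $Z_{s_k}(A_{j,k})\to Z_\infty(\gamma_j)\in\R_{>0}e^{i\pi\psi_j}$, and for $\tau=0,\pm1$,
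\begin{equation}\label{eq:atoms}
m_\infty^\tau(E)=\sum_j|Z_\infty(\gamma_j)|\,e^{\tau\psi_j},\qquad\sum_j\|\gamma_j\|\leq C\,m_\infty(E).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:decay} and \eqref{eq:close}, the function $\sum_A|Z_s(A)-Z_\infty(A)|$ is integrable in $s$. Choose $s_k$ along which it tends to $0$. By Proposition \ref{prop:support}, $\sum_A\|\bar A\|\leq Cm_s(E)$, which is bounded. So on a subsequence the classes $\gamma_j$ are constant. The phases of the $A_{j,k}$ are bounded, since $m_s^{\pm1}(E)$ is, so we may assume that they converge. The other factors contribute $o(1)$ to $m^0$. They also contribute $o(1)$ to $m^{\pm1}$, by the Cauchy--Schwarz inequality and the bound on $m^{\pm2}$.
\end{proof}

\subsection{The limiting stability condition}
Let $\cN\subset\cC$ consist of the objects with $m_\infty=0$. It is a thick subcategory, since $m_\infty$ is subadditive in triangles and additive on direct sums. By Proposition \ref{prop:support}, $\|\bar E\|\leq Cm_\infty(E)$, so the map $E\mapsto\bar E$ descends to $K_0(\cC/\cN)$. By \eqref{eq:atoms} and the discreteness of $\Gamma$, the nonzero values of $m_\infty$ are bounded below. With \eqref{eq:mono}, this gives $\delta>0$ such that, for $s$ large and real,
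\begin{equation}\label{eq:gap}
m_s(E)<\delta\quad\Longrightarrow\quad E\in\cN.
\end{equation}

\begin{proposition}\label{prop:limit}
The category $\cC/\cN$ has a stability condition $\sigma_\infty$ with central charge $Z_\infty$ and the support property on $\Gamma$. The functor $\Psi$ preserves $\cN$ and $\sigma_\infty$.
\end{proposition}
\begin{proof}
For $\phi\in\R$ and $s\leq\infty$, put
\[
d_s^\phi(E)=\tfrac12\big(e^{-\phi}m_s^1(E)+e^{\phi}m_s^{-1}(E)\big)-\Re\big(e^{-i\pi\phi}Z_s(E)\big).
\]
This is subadditive in triangles. For finite $s$, it equals $\sum_A|Z_s(A)|\,K(\phi_s(A)-\phi)$, where $K(\psi)=\cosh\psi-\cos\pi\psi$ is positive for $\psi\neq0$. By Lemma \ref{lem:atoms},
\begin{equation}\label{eq:d}
d_\infty^\phi(E)=\sum_j|Z_\infty(\gamma_j)|\,K(\psi_j-\phi).
\end{equation}
So $d_\infty^\phi$ vanishes on $\cN$ and descends to $\cC/\cN$. We define $\cP_\infty(\phi)=\{d_\infty^\phi=0\}$. These subcategories are closed under extensions and compatible with shifts. For $E\in\cP_\infty(\phi)$, we have $Z_\infty(E)=m_\infty(E)e^{i\pi\phi}$. This gives the compatibility with $Z_\infty$ and the support property.

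Let $E\in\cP_\infty(\phi)$ and $E'\in\cP_\infty(\phi')$, with $\phi>\theta>\phi'$. After replacing $E$ by an isomorphic object, a given morphism $E\to E'$ comes from $\cC$. Since $d_s^\phi(E)$ and $d_s^{\phi'}(E')$ tend to $0$, the $\sigma_s$-truncations $E_{\leq\theta}$ and $E'_{>\theta}$ have masses tending to $0$. By \eqref{eq:gap}, they lie in $\cN$ for large $s$. The composite $E_{>\theta}\to E\to E'\to E'_{\leq\theta}$ is zero, so our morphism is zero in $\cC/\cN$.

For the HN filtration of $E$, we use the $\sigma_{s_k}$-HN filtration with $k$ large. The factors other than the $A_{j,k}$ lie in $\cN$, by \eqref{eq:gap}. By \eqref{eq:mono},
\[
d_\infty^{\psi_j}(A_{j,k})\leq(1+o(1))\,|Z_{s_k}(A_{j,k})|\cosh\big(\phi_{s_k}(A_{j,k})-\psi_j\big)-|Z_\infty(\gamma_j)|\longrightarrow0.
\]
On objects with bounded $m_\infty$, only finitely many classes occur in \eqref{eq:d}, and each class determines its phase modulo $2$. So for fixed $\phi$, the nonzero values of $d_\infty^\phi$ on such objects are bounded below. Hence $A_{j,k}\in\cP_\infty(\psi_j)$ for large $k$. The $\psi_j$ are weakly decreasing, and merging factors of equal phase gives the HN filtration.

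Finally, $\Psi^{\pm1}$ takes $\sigma_s$ to $\sigma_{s\pm2\pi i}$, for one choice of signs. Applying \eqref{eq:mono} with $s'=s+2\pi(1\pm i)$ gives $m_\infty^\tau(\Psi^{\pm1}E)\leq m_\infty^\tau(E)$. So $\Psi$ preserves each $m_\infty^\tau$, and it also preserves $Z_\infty$.
\end{proof}

\subsection{Comparison with the wrapped category}
\begin{lemma}\label{lem:light}
We have $\cN\subset\cD$.
\end{lemma}
\begin{proof}
Let $E\in\cN$ be nonzero. Take $s_0$ large and real, and consider the rays from $s_0$ of direction $1\pm i$. By \eqref{eq:mono}, the mass of $E$ stays small on them. So by Proposition \ref{prop:support}, all its HN factors there have class $0$ in $\Gamma$. For these factors, \eqref{eq:close} gives $\|M\|\geq C^{-1}$, and Proposition \ref{prop:grad} gives $\Re M_1\leq-C^{-1}$ and $\Im M_1=o(1)$. Their phases move with velocity $(\Im M_1\pm\Re M_1)/\pi$, and so drift in one direction at a definite rate.

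Evaluate this at $s_0+2\pi k(1\pm i)$ and use equivariance. We find that the $\sigma_{s_0+2\pi k}$-phases of $\Psi^kE$ are all at least $k/C$, or all at most $-k/C$, for large $k$. Moving back to $s_0$ along the real axis changes the extreme phases of any object by $o(k)$, by Proposition \ref{prop:grad}(3). So the $\sigma_{s_0}$-phases of $\Psi^kE$ all tend to $+\infty$, or all tend to $-\infty$.

The slicing of $\sigma_{s_0}$ is at finite distance from a semiclassical one, whose heart has finitely many simple objects with finite dimensional graded morphism spaces. So in either case, $\Hom(E,\Psi^kE)=0$ for large $k$. The $k$-fold iterate of $\st$ therefore vanishes on $E$, and $E[1]$ is a summand of its cone. This cone lies in $\cD$, by (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ith:B}(1)]
The transformation $\st\colon\mathrm{id}\to\Psi$ descends to $\cC/\cN$. Let $\mathcal I\subset\cC/\cN$ be the thick subcategory on which it is invertible. The counit $\cup\cap\cup\to\cup$ is split surjective, so $\st$ vanishes on the image of $\cup$. By naturality of $\st$, there are no morphisms in either direction between $\mathcal I$ and $\cD/\cN$.

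If $A$ is $\sigma_\infty$-stable, then $\Psi A$ is stable of the same phase, so $\st_A$ is invertible or zero. In the first case $A\in\mathcal I$. In the second, $A$ is a summand of $\cup\cap A$, so it lies in $\cD/\cN$. The stable objects generate, and therefore
\[
\cC/\cN=\mathcal I\oplus\cD/\cN.
\]
Hence $\sigma_\infty$ restricts to a stability condition on $\mathcal I\cong\cC/\cD$. A category with a bounded t-structure is split-closed \cite{LC}, so $\mathcal I\cong\Fuk(V)$ by (F4). We let $\cl$ be the restriction of $E\mapsto\bar E$ to $\mathcal I$. A closed brane is orthogonal to the image of $\cup$, whose objects are supported near infinity. So it lies in $\mathcal I$, and (F2) identifies its class.
\end{proof}

\subsection{Smooth divisors}
When the boundary is smooth, we can compute the monodromy of the fiber, and the second summand disappears.

\begin{proof}[Proof of Theorem \ref{ith:B}(2)]
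Let $\xi$ be the section of $\mathcal O(D)$ defining $D$, and let $a\geq0$ be the order of $\Omega$ along $D$. Embed $V$ by the functions $x_j=\xi_j/\xi^l$, where the $\xi_j$ are a basis of sections of a very ample $\mathcal O(lD)$. Then $\Phi=\varphi/\xi^p$ with $p=ld$, and $\{\varphi=0\}$ is smooth and transverse to $D$, by Bertini's theorem.

In the total space of $\mathcal O(D)$, consider
\[
U=\{y^p=\varphi,\ y\neq0\},\qquad\nu=\xi/y\colon U\to\C.
\]
For $\nu\neq0$, the fiber $U_\nu$ is $\Phi^{-1}(\nu^{-p})$. For small $\nu$, including $0$, the fibers are smooth and have a simultaneous smooth compactification with smooth boundary. The potential $\sum|\xi_j/y^l|^2$ makes them a family of Liouville manifolds over a disk. For $\nu\neq0$, this potential is the constant multiple $|\nu|^{2l}|x|^2$ of the usual one. So the $p$th power of the monodromy of $F$ is isotopic to the identity.

An object $\cup L$ is the product of $L$ with a small arc near the stop, in the coordinate $\log\Phi$. So $\Psi$ acts on it through the monodromy of $F$, graded by the form $\Omega/d\log\Phi$. Since $U\to Y$ is \'etale, this form is $\nu^{a+1}$ times a fiberwise volume form on the family over the disk. We conclude that
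\[
\Psi^p(\cup L)\cong\cup L\,[\pm2(a+1)].
\]
But $\Psi$ preserves phases in $\cC/\cN$, and $a+1>0$. So $\cup L\in\cN$, and $\cN=\cD$. Every brane can be moved off the stop, so the claim follows from (F2).
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:far}}\label{app:est}
Positive continuous semialgebraic functions on $V$ are bounded above and below by powers of $1+|x|$ \cite{BCR}. So there is a constant $c\geq1$, depending only on $V\subset\C^m$ and $\Omega$, with the following property. For $p\in V$ large, the part of $V$ within distance $|p|^{-c}$ of $p$ lies in a graph of slope at most $1$ over the ball of radius $|p|^{-c}$ in $T_pV$. On this graph, $\Omega=\psi\,dy_1\cdots dy_n$, with $|\psi/\psi(0)-1|\leq1/2$ and $|p|^{-c}\leq|\psi(0)|\leq|p|^c$. We take
\[
e\geq4c+12.
\]
Put $z=w/u$, $t=|z|$ and $h=g+\Phi/z$, so that $f=wh$. We assume that $t$ is large and $|w|\geq1$.

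\subsection{Critical points}
By Lemma \ref{lem:tame} for $g$ and $\Phi$,
\begin{equation}\label{eq:shell}
|\nabla h|\geq1\quad\text{for }C\leq|x|\leq t/C\text{ and for }|x|\geq Ct.
\end{equation}
So each critical point $p$ of $h$ is either {\bf near}, and converges to a critical point of $g$, or {\bf far}, with $|p|\asymp t$. Write $\mu=h(p)$.

The points $p$ are algebraic functions of $z$ and of the coefficients of $(\Phi,g)$. Near a general pair, they have Puiseux expansions in $1/z$ whose coefficients are holomorphic in $(\Phi,g)$. We may assume that the leading coefficients of $p$, of $\mu$, and of differences of critical values do not vanish at our pair. Then differentiating any of these with respect to $g$ does not increase its order in $t$. For a variation $\dot g$, which is any polynomial of degree at most $e$, we have
\[
\dot\mu=\dot g(p),\qquad\operatorname{Hess}_p(h)\,\dot p=-d\dot g|_{T_pV}.
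\]

Let $p$ be far. The first formula gives $|\mu|\asymp t^e$. The differentials at $p$ of bounded combinations of monomials of degree $e$ fill a ball of radius $\asymp t^{e-1}$. Since $\dot p=O(t)$, the second formula gives $\operatorname{Hess}_p(h)^{-1}=O(t^{2-e})$. By Cauchy's estimate on the graph,
\begin{equation}\label{eq:taylor}
h-\mu=\tfrac12\operatorname{Hess}_p(h)(y,y)+O(t^{e-1+2c}|y|^3).
\end{equation}
So any other critical point $p'$ has $|p-p'|\geq C^{-1}t^{-1-2c}$.

Suppose that $|h(p)-h(p')|\asymp t^\kappa$. Then $\dot g(p)-\dot g(p')=O(t^\kappa)$ for every $\dot g$. Apply this to $x_j^{e-1}$ and to the monomials $x_j^{e-1}x_k$, where $|x_j(p)|\asymp t$. We obtain $t^{e-1}|p-p'|=O(t^{\kappa+1})$, and so
\begin{equation}\label{eq:sep}
\kappa\geq e-3-2c\geq2.
\end{equation}

\subsection{Thimble integrals}
Let $\Pi(\varrho)$ be the integral of $\Omega$ over the part of a thimble of $p$ where $|h-\mu|\leq\varrho$. If $p$ is near, then $\Pi(\varrho)=b\varrho^{n/2}(1+O(\varrho))$ for small $\varrho$, uniformly, with $|b|\asymp1$.

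If $p$ is far, make a linear substitution of norm $O(t^{1-e/2})$ which turns \eqref{eq:taylor} into $\sum y_j^2+O(t^{-4}|y|^3)$. This holds on the ball $|y|\leq t$, on which $\psi/\psi(0)=1+O(t^{-4})$. By the holomorphic Morse lemma,
\[
\Pi(\varrho)=b\varrho^{n/2}(1+O(t^{-1}))\quad\text{for }\varrho\leq t,\qquad t^{-C}\leq|b|\leq t^C.
\]

In both cases, we claim that for all $\varrho$,
\begin{equation}\label{eq:tail}
|\Pi(\varrho)|\leq C(1+|p|+\varrho)^C.
\end{equation}
The thimble is swept out by parallel transport, at speed $1/|\nabla h|$. By \eqref{eq:shell}, the part we integrate over lies in a ball of radius $R=C(1+|p|+\varrho)$. (A near thimble needs $\varrho\geq t/C$ to cross the inner region of \eqref{eq:shell}.) The integral depends only on its homology class in this ball, relative to the fiber of $h$.

These pairs form a semialgebraic family, with parameters $z$, $p$, $\varrho$ and the direction of the ray. By Hardt's theorem \cite[\S9.3]{BCR}, the family is trivial over finitely many connected semialgebraic pieces, and on each piece the class of the thimble is constant. So it is represented by a semialgebraic chain of bounded complexity. Such a chain has volume at most $CR^n$, by Crofton's formula, and \eqref{eq:tail} follows.

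Now let $\ep\in[0,\pi/3]$ and put $v=|w|e^{-i\ep}$, so that $\Re v\geq|w|/2$. Then
\[
Z_f(\Delta^\ep)=e^{-w\mu}\,v\int_0^\infty e^{-v\varrho}\,\Pi(\varrho)\,d\varrho=c_n\,b\,v^{-n/2}e^{-w\mu}(1+o(1)),
\]
where $c_n>0$, and the error tends to $0$ as $\min(|w|,t)\to\infty$. Since $\arg b=\pi\vartheta-n\ep/2$, this is the second condition of Definition \ref{def:sc}, with $a=c_n|b||w|^{-n/2}$.

For two near points, $|\lambda_j-\lambda_k|\asymp|w|$ and $a_j\asymp a_k$. If either point is far, then $|\lambda_j-\lambda_k|\geq|w|t^2/C$ by \eqref{eq:sep}, while $|\log(a_j/a_k)|\leq C\log t$. This gives the first condition. The lower bound on $a_j$ follows from $|\mu|\asymp t^e$ for far points.\qed

\section{Curved deformations}\label{app:def}
The result of this appendix is due to \cite{HKKP}, and is a form of Langton's semistable reduction \cite{Lan}. We include a proof of the precise version that we use.

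Let $\mathcal A$ be a cohomologically unital $A_\infty$-category over $\Bbbk$, and let $\mathcal A_q$ be a curved deformation of it over $\Bbbk[[q]]$. A {\bf model} is an $A_\infty$-module $P$ over $\mathcal A_q$ whose underlying spaces are $P_0[[q]]$, and whose reduction $P_0$ is a perfect $\mathcal A$-module. For example, objects with bounding cochains give models. Models form a pretriangulated dg category over $\Bbbk[[q]]$. The {\bf generic fiber} is its homotopy category with $q$ inverted.

\begin{proposition}
A stability condition on perfect $\mathcal A$-modules induces one on the generic fiber. The class of $P$ is that of $P_0$, and an object is semistable of phase $\phi$ if it has a model whose reduction is.
\end{proposition}
\begin{proof}
Morphism complexes are $q$-adically complete and torsion-free. So $\Hom(P_0,P_0')=0$ implies $\Hom(P,P')=0$, which gives the required vanishing between semistable objects. If $P_0$ is nonzero and semistable, then $\Hom(P_0,P_0[-1])=0$. So $\Hom(P,P)$ is torsion-free, and $P$ is nonzero in the generic fiber.

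Given a model, choose $P$ among the generically isomorphic models of the same class so that $m(P_0)$ is minimal. This is possible by the support property. We claim that the HN filtration of $P_0$ lifts to $P$. Let $A\to P_0\to A'$ be its first step. We may assume that $P_0=A\oplus A'$ as a graded space, with $A$ a submodule. Indeed, a model can be transported along a quasi-isomorphism of reductions order by order in $q$, since the obstructions lie in an acyclic complex.

Suppose that the component of the module structure of $P$ from $A$ to $A'$ has order $q^k$. Its leading term is a cocycle, and defines $\omega\in\Hom(A,A'[1])$. The submodule $P'=A[[q]]\oplus q^kA'[[q]]$ is another model of the same object and class, with a triangle
\[
A'\to P'_0\to A\xrightarrow{\ \omega\ }A'[1].
\]
If $\omega\neq0$, then $H^0_\theta(\omega)\neq0$ for all $\theta$ slightly below $\phi(A)$, and its image has phases less than $\theta+1$. By \eqref{eq:crofton}, $m(P'_0)<m(A)+m(A')=m(P_0)$, contradicting minimality.

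So $\omega=0$, and a gauge transformation $1+O(q^k)$ increases $k$. These transformations converge, and exhibit $P$ as an extension of models with reductions $A$ and $A'$. The second model is again minimal. Otherwise we could replace it by a better one, multiply the extension class by a large power of $q$, and decrease $m(P_0)$. The claim follows by induction.

We have obtained HN filtrations in the generic fiber, whose factors have classes adding up to that of $P_0$. If $P$ is generically zero, there are no factors, and so $P_0$ has class $0$. Hence classes are well defined on the generic fiber. The support property is inherited from the reductions.
\end{proof}

Applying this to the stability condition of Theorem \ref{ith:B} proves Theorem \ref{ith:C}.

\begin{thebibliography}{HKKP}
\bibitem[BM]{BM} A. Bayer and E. Macr\`i, \emph{The space of stability conditions on the local projective plane}, Duke Math. J. 160 (2011).
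\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Bez]{Bez} R. Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory 7 (2003).
\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[BES]{BES} M. S. Borman, M. El Alami and N. Sheridan, \emph{Maurer--Cartan elements in symplectic cohomology from compactifications}, arXiv:2408.09221.
\bibitem[Br1]{Br1} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
\bibitem[Br2]{Br2} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem[BQS]{BQS} T. Bridgeland, Y. Qiu and T. Sutherland, \emph{Stability conditions and the $A_2$ quiver}, Adv. Math. 365 (2020).
\bibitem[BS]{BS} T. Bridgeland and I. Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES 121 (2015).
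\bibitem[CFU]{CFU} C. Chester, B. Friedman and F. Ursell, \emph{An extension of the method of steepest descents}, Proc. Cambridge Philos. Soc. 53 (1957).
\bibitem[Dou]{Dou} M. Douglas, \emph{Dirichlet branes, homological mirror symmetry, and stability}, Proc. ICM, Beijing, 2002.
\bibitem[Fan]{Fan} Y.-W. Fan, \emph{Special Lagrangians and Bridgeland stable objects beyond geometric stability conditions: the product case}, arXiv:2602.03041.
\bibitem[GMW]{GMW} B. Gammage, M. McBreen and B. Webster, \emph{Homological mirror symmetry for hypertoric varieties II}, arXiv:1903.07928.
\bibitem[GPS]{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
\bibitem[GP]{GP} E. Giroux and J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).
\bibitem[HKK]{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).
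\bibitem[HKKP]{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Towards categorical K\"ahler geometry}, arXiv:2609.00978.
\bibitem[HJR]{HJR} D. Halpern-Leistner, J. Jiang and A.-A. Robotis, \emph{Quasi-convergence of stability conditions}, arXiv:2401.00600.
\bibitem[Ike]{Ike} A. Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021).
\bibitem[Joy]{Joy} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015).
\bibitem[KaS]{KaS} A. Kapota and J. Solomon, \emph{Toward the abelian category of positive Lagrangians}, arXiv:2611.17282.
\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.
\bibitem[Lan]{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
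\bibitem[LC]{LC} J. Le and X.-W. Chen, \emph{Karoubianness of a triangulated category}, J. Algebra 310 (2007).
\bibitem[Li]{Li} C. Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.
\bibitem[Mac]{Mac} E. Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. 14 (2007).
\bibitem[PS]{PS} T. Perutz and N. Sheridan, \emph{Constructing the relative Fukaya category}, arXiv:2203.15482.
\bibitem[Rab]{Rab} M. Rabah, \emph{The relative Fukaya category as a closed-open deformation}, arXiv:2607.03234.
\bibitem[Se1]{Se1} P. Seidel, \emph{Fukaya categories and deformations}, Proc. ICM, Beijing, 2002.
\bibitem[Se2]{Se2} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Math. Soc., 2008.
\bibitem[Smi]{Smi} I. Smith, \emph{Quiver algebras as Fukaya categories}, Geom. Topol. 19 (2015).
\bibitem[Syl]{Syl} Z. Sylvan, \emph{Orlov and Viterbo functors in partially wrapped Fukaya categories}, arXiv:1908.02317.
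\end{thebibliography}

\end{document}
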